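\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\IA}{IA}
\DeclareMathOperator{\PF}{PF}
\newcommand\Z{{\mathbf Z}}
\newcommand\R{{\mathbf R}}
\newcommand\Lam{\mathcal L}
\newcommand\Ray{\mathcal R}
\newcommand\B{\mathcal B}
\newcommand\bd{\partial}

\title{Virtual embeddings of $\Out(F_n)$ in $\Out(F_m)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a finite index subgroup of $\Out(F_n)$, where $n\ge 4$. We prove that, for every $m$, each injective homomorphism $\Gamma\to\Out(F_m)$ is obtained by lifting to a finite cover of a graph of rank $n$. Hence $\Out(F_n)$ virtually embeds in $\Out(F_m)$, $m\ge2$, exactly when $n-1$ divides $m-1$, and it never virtually embeds in $\Aut(F_m)$. We also prove that if $\Out(F_n)$ itself embeds in $\Out(F_m)$ with $m>n$, then $m\ge 2^n(n-1)+1$. This bound is sharp for even $n$.
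\end{abstract}

\tableofcontents

\section{Introduction}

Write $F_n$ for a free group of rank $n$. Much of what is known about the rigidity of $\Out(F_n)$ is modelled on lattices in higher rank Lie groups. There, Mostow's theorem describes isomorphisms between lattices, while Margulis's superrigidity theorem describes homomorphisms into arbitrarily large linear groups.

The counterpart of Mostow's theorem is due to Farb and Handel \cite{FaH}: if $n\ge4$ and $\Gamma<\Out(F_n)$ has finite index, then every injection $\Gamma\to\Out(F_n)$ is a conjugation. Horbez--Wade \cite{HW} and Hensel--Horbez--Wade \cite{HHW} extended this to $n=3$, and to many subgroups of infinite index such as the Torelli group. Guirardel--Horbez \cite{GH2} proved measure equivalence rigidity, and Bridson--Wade \cite{BW} computed the commensurator of $\Aut(F_n)$. None of these results treats embeddings into a target of larger rank.

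For $m>n$ there are embeddings $\Out(F_n)\to\Out(F_m)$ that come from finite covers of graphs \cite{BP,ALS,BV}. In particular, Bridson and Vogtmann \cite{BV} embed $\Out(F_n)$ when $m=r^n(n-1)+1$ with $r$ prime to $n-1$, and they embed a finite index subgroup whenever $m=d(n-1)+1$. They ask for which $m$ an embedding of $\Out(F_n)$ exists. Improving on \cite{Kh} and \cite{BV}, Kielak \cite{Ki} showed that for $n\ge6$ every homomorphism $\Out(F_n)\to\Out(F_m)$ has finite image if $n<m<\binom n2$, or if $n$ is even and $n<m<\binom{n+1}2$. These obstructions come from finite subgroups, so they say nothing about a torsion free $\Gamma$. We know of no earlier result that rules out an embedding of such a $\Gamma$ even in $\Out(F_{n+1})$.

Here we show that covers account for all embeddings, for every $\Gamma$ and every $m$.

\subsection{Statement of results}

By a \emph{covering} we mean an injective homomorphism $\kappa:F_m\to F_n$ whose image has finite index. A homomorphism $\Phi$ from a subgroup $\Gamma<\Out(F_n)$ to $\Out(F_m)$ is \emph{induced by $\kappa$} if for each $\gamma\in\Gamma$ there are representatives $\hat\gamma\in\Aut(F_n)$ of $\gamma$ and $\alpha\in\Aut(F_m)$ of $\Phi(\gamma)$ such that
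$$\kappa\circ\alpha=\hat\gamma\circ\kappa .$$
Topologically, $\Phi(\gamma)$ is a lift of the homotopy equivalence $\gamma$ to the cover of the rose determined by $\kappa$.

\begin{theorem}\label{main}
Let $n\ge4$ and $m\ge2$, and let $\Gamma<\Out(F_n)$ have finite index. Then every injective homomorphism $\Phi:\Gamma\to\Out(F_m)$ is induced by a covering.
\end{theorem}

When $m=n$ a covering is an isomorphism, and Theorem~\ref{main} is the theorem of Farb and Handel. Our proof does not use their theorem. It also uses much less than injectivity. Following \cite{FaH}, call an outer automorphism \emph{elementary} if it is a nontrivial power of a Nielsen transformation $x_i\mapsto x_jx_i$ in some basis.

\begin{theorem}\label{weak}
Let $n\ge 4$ and $m\ge2$, let $\Gamma<\Out(F_n)$ have finite index, and let $\Phi:\Gamma\to\Out(F_m)$ be a homomorphism. Assume one of the following.
\begin{enumerate}
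\item[(a)] For some basis, $\Phi(\Gamma\cap E)$ is not virtually abelian, where $E$ is the rank two free group generated by $x_3\mapsto x_1x_3$ and $x_3\mapsto x_2x_3$.
\item[(b)] $n\ge5$, and some elementary element of $\Gamma$ has image of infinite order.
\end{enumerate}
Then $\Phi$ is injective and is induced by a covering.
\end{theorem}

\noindent{\bf Which ranks occur. }Theorem~\ref{main} shows that the list of ranks in \cite[Proposition~2.5]{BV} is complete.

\begin{corollary}\label{ranks}
Let $n\ge4$ and $m\ge2$. Some finite index subgroup of $\Out(F_n)$ embeds in $\Out(F_m)$ if and only if $n-1$ divides $m-1$.
\end{corollary}

\begin{corollary}\label{noaut}
For $n\ge4$, no finite index subgroup of $\Out(F_n)$ embeds in any $\Aut(F_m)$.
\end{corollary}

\noindent{\bf Embedding the whole group. }For embeddings of $\Out(F_n)$ itself, Kielak's quadratic bound can be replaced by an exponential one. For even $n$ it matches the construction of Bridson and Vogtmann.

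\begin{corollary}\label{exp}
Let $m>n\ge4$. If $\Out(F_n)$ embeds in $\Out(F_m)$ then $m\ge2^n(n-1)+1$. If $n$ is even, the least such $m$ is exactly $2^n(n-1)+1$.
\end{corollary}

\noindent{\bf What is not covered. }Theorem~\ref{main} fails for $n=2$, since $\Out(F_2)$ is virtually free. Our method needs to split $F_n$ into two nonabelian factors, so it leaves $n=3$ open. We also do not decide whether a homomorphism that fails the hypotheses of Theorem~\ref{weak} must have finite image.

\medskip\noindent{\bf Comparison with the equal rank case. }The proofs in \cite{FaH} and \cite{HHW} exploit subgroups that are as large as the target allows: abelian groups of rank $2n-3$ in the first, and products of $2n-4$ free groups in the second. When $m$ is large, the images of these subgroups are far from maximal. We keep from \cite{HW,HHW} the idea, credited there to Bridson, of working with commuting free groups of twists. In place of maximality we use the fact that two such groups can be conjugate to their own diagonal. This is the relation by which Formanek and Procesi \cite{FP} proved nonlinearity; its consequences for mapping class group targets were studied in \cite{BHT}.

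\subsection{Outline of the proof of Theorem~\ref{main}}

Fix a decomposition $F_n=C*D$ with both factors nonabelian. Conjugating $C$ by one of its elements, and $D$ by one of its elements, defines a homomorphism $J:C\times D\to\Out(F_n)$. We build the covering from $\Phi\circ J$.

\medskip\noindent{\bf Step 1 (Reduction to decompositions): }It is enough to attach a covering to each decomposition in a natural way, and to show that Nielsen moves do not change it (\S\ref{s:reduction}).

\medskip\noindent{\bf Step 2 (Counting): }The Formanek--Procesi relation forces the attracting laminations and attracting rays of the image of a twist to have finite orbits under the whole group of twists (\S\ref{s:count}).

\medskip\noindent{\bf Step 3 (Twists go to twists): }It follows that, up to a virtually solvable error, the image of a group of twists acts by twists on a free splitting of $F_m$. The edges of this splitting give clopen subsets of $\bd F_m$, which add when commuting twists are multiplied (\S\ref{s:trees}).

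\medskip\noindent{\bf Step 4 (Building the covering): }The group $J(C)$ factors into commuting twists in one way for each vertex of the Cayley tree of $D$. Additivity turns these factorizations into maps from clopen subsets of $\bd F_m$ onto $\bd D$ (\S\ref{s:proj}). Using these maps and their analogues for $\bd C$, we identify the splitting attached to $\Phi\circ J$ with the Bass--Serre tree of $C*D$. An averaging argument removes the solvable error (\S\ref{s:cover}).

\medskip\noindent{\bf Step 5 (Changing the decomposition): }The covering can be read off from twists that neighboring decompositions have in common (\S\ref{s:move}).

\section{Splittings, boundaries and growth}\label{s:background}

\noindent{\bf Notational conventions. }We write $F$ for $F_m$, where $m\ge2$, and $\bar y$ for $y^{-1}$. In any group, $i_x$ is the map $y\mapsto xyx^{-1}$. We identify $x\in F$ with $i_x\in\Aut(F)$. The outer class of an automorphism $\alpha$ is $[\alpha]$, and its fixed subgroup is $\Fix(\alpha)$. A \emph{lift} of a homomorphism $\rho:H\to\Out(F)$ is a homomorphism $s:H\to\Aut(F)$ with $[s(h)]=\rho(h)$. The kernel of the action of $\Out(F)$ on $H_1(F;\Z/3)$ is $\IA(F,3)$.

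\subsection{Boundaries and free splittings}

Let $U,V<F$ be finitely generated. We use the following standard facts freely. First, $\bd U\cap\bd V=\bd(U\cap V)$. Second, $U$ acts properly and cocompactly on $\bd F\setminus\bd U$. Third, if $x_k\in U$ converges to $\eta\in\bd U$, then $x_k\xi\to\eta$ uniformly for $\xi$ in compact subsets of $\bd F\setminus\bd U$.

A \emph{free splitting} is a simplicial tree $T$ on which $F$ acts minimally, without inversions and with trivial edge stabilizers. We allow $T$ to be a point or to have vertices of valence two. The stabilizer $F_v$ of a vertex is a free factor. A nontrivial subgroup with no hyperbolic element fixes exactly one vertex. The boundary $\bd F$ is the disjoint union of the sets $\bd F_v$ and the set of ends of $T$. The points that lie on the terminal side of an oriented edge $e$ form a nonempty clopen set $Y_e\subset\bd F$, the \emph{branch} of $e$.

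A subgroup of $\Out(F)$ \emph{preserves} $T$ if the action of $F$ extends to its preimage in $\Aut(F)$, and the induced action on the graph $T/F$ is trivial. Each element of the subgroup then has exactly one representative fixing a given edge.

\subsection{Deep subgroups and germs}

\begin{lemma}\label{germ}
Let $\tau,\tau':H\to F$ be homomorphisms with $\tau(H)$ nonabelian. Let $H'$ be normal in $H$ with $H/H'$ virtually solvable. Then $\tau(H')$ is nonabelian, and if $\tau'=\tau$ on $H'$ then $\tau'=\tau$.
\end{lemma}

\begin{proof}
The group $\tau(H')$ is a nontrivial normal subgroup of the nonabelian free group $\tau(H)$, so it is nonabelian. If $\tau'=\tau$ on $H'$, then each $\tau'(h)^{-1}\tau(h)$ centralizes $\tau(H')$ and is therefore trivial.
\end{proof}

Let $C$ be a finitely generated nonabelian free group. A subgroup of $C$ is \emph{deep} if it contains a term of the derived series of a finite index subgroup. Finite intersections and commutator subgroups of deep subgroups are deep, and each deep subgroup contains a deep characteristic subgroup of $C$. A \emph{germ} on $C$ is a homomorphism defined on a deep subgroup, two being identified if they agree on a deep subgroup. By Lemma~\ref{germ}, a germ with values in $F$ is nontrivial if and only if one, or equivalently each, of its representatives has nonabelian image.

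\subsection{Growth and fixed points}

For $\phi\in\Out(F)$, let $\Lam(\phi)$ be the set of attracting laminations of $\phi$ together with those of $\phi^{-1}$. It does not change when $\phi$ is replaced by a nonzero power. We say that $\phi$ is \emph{PG} (polynomially growing) if $\Lam(\phi)=\emptyset$, and that a subgroup is PG if all its elements are. We need four known results.

\begin{enumerate}
\item[(F1)] The size of $\Lam(\phi)$ is bounded in terms of $m$ \cite{BFH1,Le}. For each attracting lamination $\lambda$ there is a homomorphism $\PF_\lambda$ from the stabilizer of $\lambda$ to $\Z$, with $\PF_\lambda(\psi)\ne0$ if and only if $\lambda\in\Lam(\psi)$ \cite[Corollary~3.3.1]{BFH1}.
\item[(F2)] Solvable subgroups of $\Out(F)$ are finitely generated and virtually abelian \cite{BFH3}. The same holds in $\Aut(F)<\Out(F_{m+1})$. Consequently, in either group, an element that normalizes a free abelian subgroup has a power that centralizes it.
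\item[(F3)] Let $\alpha\in\Aut(F)$. Every fixed point of $\alpha$ in $\bd F\setminus\bd\Fix(\alpha)$ is attracting or repelling, and these points form at most $4m$ orbits under $\Fix(\alpha)$ \cite{GJLL}.
\item[(F4)] An automorphism of a nontrivial finitely generated free group has at least two periodic points in the boundary \cite{LL}.
\end{enumerate}

A point as in (F3) has trivial stabilizer in $F$, because $\alpha$ would fix a generator of that stabilizer. It is also an isolated fixed point of each power $\alpha^k\ne 1$, and so it does not lie in $\bd\Fix(\alpha^k)$.

The next lemma is a form of the Kolchin theorem of \cite{BFH2} that does not require finite generation.

\begin{lemma}\label{kolchin}
Every PG subgroup $H<\IA(F,3)$ preserves a free splitting with exactly one orbit of edges.
\end{lemma}

\begin{proof}
Let $\mathcal F$ be a maximal proper $H$-invariant free factor system, possibly empty. If it is the system of vertex groups of a one-edge free splitting, then $H$ preserves that splitting \cite[Lemma~2.6]{HW}. Suppose it is not. In $\IA(F,3)$, periodic conjugacy classes of free factors are fixed \cite[Part~II, Theorem~3.1]{HM}. So no proper free factor relative to $\mathcal F$ is $H$-periodic. By \cite[Theorem~1]{GH1}, there is then $\phi\in H$ for which no such factor is $\phi$-periodic.

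Represent a power of $\phi$ by an improved relative train track map realizing $\mathcal F$ \cite[Theorem~5.1.5]{BFH1}. As $\phi$ is PG, the top stratum is a single edge. It defines a $\phi$-periodic one-edge free splitting relative to $\mathcal F$. One of its vertex groups is a proper relative free factor, a contradiction.
\end{proof}

\section{The reduction and the corollaries}\label{s:reduction}

From now on $n\ge4$, the subgroup $\Gamma<\Out(F_n)$ has finite index, and $\Phi:\Gamma\to\Out(F)$ is a homomorphism, not assumed injective.

\subsection{Reduction to decompositions}

A \emph{decomposition} is an ordered pair $(C,D)$ of nonabelian subgroups with $F_n=C*D$. Choose a basis $y_1,\dots,y_r$ of $D$ and put $\B=\{y_1^{\pm1},\dots,y_r^{\pm1}\}$. For $y\in\B$ and $w\in C$, the \emph{twist} $E_y(w)\in\Out(F_n)$ is the class of the automorphism
$$y\mapsto\bar wy$$
that fixes $C$ and the elements of $\B\setminus\{y,\bar y\}$. The maps $E_y:C\to\Out(F_n)$ are injective homomorphisms, and their images commute with one another.

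If $D'$ is obtained from $D$ by replacing one element $y$ of a basis by $cy$, with $c\in C$, we call $(C,D)$ and $(C,D')$ \emph{adjacent}. We also call $(D,C)$ and $(D',C)$ adjacent. Since Nielsen moves and inversions connect any two bases of $F_n$, any two decompositions with the same ranks are joined by a chain of adjacent ones.

Two coverings $F\to F_n$ are \emph{equivalent} if they differ by an inner automorphism of $F_n$. The group $\Gamma$ acts on equivalence classes by $\gamma\cdot[\kappa]=[\hat\gamma\circ\kappa\circ\alpha^{-1}]$, where $\hat\gamma$ represents $\gamma$ and $\alpha$ represents $\Phi(\gamma)$. Thus $\Phi$ is induced by $\kappa$ exactly when $\Gamma$ fixes $[\kappa]$. Sections~\ref{s:count}--\ref{s:move} prove the following.

\begin{proposition}[Coverings from decompositions]\label{key}
Suppose that $\Phi(\Gamma\cap E_y(C))$ is not virtually abelian, for some decomposition $(C,D)$ and some $y\in\B$. Then to each decomposition $(C',D')$ with the same ranks one can assign a class of coverings $\kappa(C',D')$, so that:
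\begin{enumerate}
\item $\kappa(\hat\gamma C',\hat\gamma D')=\gamma\cdot\kappa(C',D')$ whenever $\hat\gamma$ represents $\gamma\in\Gamma$;
\item adjacent decompositions are assigned the same class.
\end{enumerate}
\end{proposition}

For part (b) of Theorem~\ref{weak} we need one more fact. A related statement about homology classes is proved in \cite{FHe}.

\begin{lemma}\label{characters}
Let $C$ be free with basis $x,t,t'$, and let $G$ be a characteristic subgroup of finite index. Suppose that the homomorphism $\chi:G\to\R$ is preserved by some power of each automorphism of $C$. Then $\chi$ vanishes on $G\cap\langle x\rangle$.
\end{lemma}

\begin{proof}
Let $w\in G\cap\langle x\rangle$, and define $f:C/G\to\R$ by $f(g)=\chi(gwg^{-1})$. View $G$ as the fundamental group of the Cayley graph of $C/G$. The $j$th power of $t\mapsto wt$ changes $\chi$ by $j$ times the cochain that equals $f(g)$ on the $t$-edge leaving $g$ and vanishes on edges with other labels. This cochain is therefore a coboundary. So there is $p:C/G\to\R$ with $f(g)=p(gt)-p(g)$ and $p(gt')=p(g)$. In the same way $f(g)=p'(gt')-p'(g)$ for some $p'$. Summing over $C/G$ gives
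$$\sum f(g)^2=-2\sum f(g)p(g)=-2\sum\bigl(p'(gt')p(gt')-p'(g)p(g)\bigr)=0.$$
Hence $\chi(w)=f(1)=0$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{weak}, assuming Proposition~\ref{key}]
Injectivity implies (a), and (a) is a case of the hypothesis of Proposition~\ref{key}. We check that (b) also implies that hypothesis. Write the given elementary element as $E_y(x^k)$, where $C$ has rank three and $x$ is a basis element of $C$. Suppose that $\Phi(\Gamma\cap E_y(C))$ is virtually abelian. Choose a characteristic subgroup $G<C$ of finite index with $E_y(G)\subset\Gamma$ and with $A=\Phi E_y(G)$ free abelian. For $\nu\in\Aut(C)$, the class $[\nu*\mathrm{Id}]$ conjugates $E_y$ to $E_y\circ\nu$. So by (F2) some power of $\nu$ preserves $\Phi E_y:G\to A$. Lemma~\ref{characters} now shows that $\Phi E_y(x^k)$ has finite order, contrary to (b).

Thus Proposition~\ref{key} applies in every case. By (2) it yields a single class $[\kappa]$, and by (1) this class is fixed by $\Gamma$. So $\Phi$ is induced by $\kappa$. Finally, if $\Phi(\gamma)=1$, then some representative of $\gamma$ is the identity on the finite index subgroup $\kappa(F)$. Roots in $F_n$ are unique, so $\gamma=1$.
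\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{ranks}]
A subgroup of index $d$ in $F_n$ has rank $d(n-1)+1$, so the condition is necessary by Theorem~\ref{main}. It is sufficient by \cite[Proposition~2.5]{BV}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{noaut}]
The standard copy of $\Aut(F_m)$ in $\Out(F_{m+1})$ fixes the conjugacy class of the last basis element. If $\Gamma$ embedded in it, then by Theorem~\ref{main} the group $\Gamma$ would fix a nontrivial cyclic word in $F_n$. Let $y$ be a letter of this word, and cut the word at the occurrences of $y^{\pm1}$. Choose a word $w\ne1$ in the other letters that commutes with none of the nontrivial pieces. The images of the cyclic word under $y\mapsto w^ky$ have unbounded length, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{exp}]
Sharpness is \cite{BV} with $r=2$. By Theorem~\ref{main}, it remains to prove the following: if $K<F_n$ is a proper finite index subgroup whose conjugacy class is $\Aut(F_n)$-invariant, then $F_n/K$ has at least $2^n$ points.

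Let $k<n$ be the largest rank of a free factor that fixes a point of $F_n/K$. By invariance, every free factor of rank $k$ fixes a point. Say that two subgroups \emph{clash} if the group they generate contains a free factor of $F_n$ of rank $k+1$. Such subgroups have no common fixed point. Put $A=\{1,\dots,n\}$. For $S\subset A$, let $x_S$ be the product of the basis elements $x_i$, $i\in S$, in increasing order. If $S\ne S'$, some letter occurs exactly once in $x_S^{-1}x_{S'}$, so this element is primitive.

If $k=0$, the $2^n$ cosets $x_SK$ are therefore distinct.

If $2\le k\le n-2$, consider the free factors $\langle x_1x_{S_1},\dots,x_kx_{S_k}\rangle$ with $S_i\subset\{k+1,\dots,n\}$. Each is complementary to $\langle x_{k+1},\dots,x_n\rangle$, and any two generate a group containing a primitive element of this complement. So they clash in pairs. There are $2^{k(n-k)}\ge2^n$ of them.

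In the remaining cases, for nonempty $S\subset A$ put
$$L_S=\langle x_S\rangle\ \text{ if }k=1,\qquad L_S=\langle x_l,\ x_i\bar x_j: l\notin S,\ i,j\in S\rangle\ \text{ if }k=n-1.$$
Considering an index that lies in just one of $S$ and $S'$, one sees that $L_S$ and $L_{S'}$ clash for $S\ne S'$. In the same way $\bar x_1L_Ax_1$ clashes with $L_S$ for $S\ne A$. Also $L_A$ clashes with $\langle x_1\rangle$. So if $p_S$ is fixed by $L_S$, then the $2^n-1$ points $p_S$ and the point $\bar x_1p_A$ are all distinct.
\end{proof}

\section{Counting laminations and rays}\label{s:count}

In this section we constrain the dynamics of the image of a group of twists.

\subsection{Rays and tame subgroups}

Let $\phi\in\IA(F,3)$ be PG. Call an automorphism \emph{singular} if it fixes at least three points of $\bd F$. Let $\Ray_0(\phi)$ be the set of orbits $F\cdot P$, where $P\in\bd F\setminus\bd\Fix(\alpha)$ is fixed by a singular representative $\alpha$ of $\phi$. The set of \emph{rays} of $\phi$ is
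$$\Ray(\phi)=\bigcup_{k\ge1}\Ray_0(\phi^k).$$
These are a variant of the eigenrays of \cite{FeH}. By the remark after (F4), $\Ray_0(\phi^k)\subset\Ray_0(\phi^{kl})$.

\begin{lemma}\label{invariants}
Let $I=\Lam$, or let $I=\Ray$ and consider only PG elements $\phi,\psi$ of $\IA(F,3)$.
\begin{enumerate}
\item $I(\phi)$ is finite.
\item $I(\phi^{-1})=I(\phi)$, and $I(\theta\phi\theta^{-1})=\theta I(\phi)$ for $\theta\in\Out(F)$.
\item If $\phi$ and $\psi$ commute, then $I(\phi\psi)\subset I(\phi)\cup I(\psi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (2) is clear. For $\Lam$, items (1) and (3) follow from (F1), since each element of $\Lam(\phi\psi)$ is fixed by powers of $\phi$ and $\psi$. In particular a product of commuting PG elements is PG. Now let $I=\Ray$.

For (1) it suffices to bound $|\Ray_0(\phi)|$ in terms of $m$. By (F3), it is enough to bound the number of $F$-conjugacy classes of singular representatives $\alpha$. Let $T$ be a one-edge free splitting preserved by $\phi$. An automorphism that is hyperbolic on $T$ fixes only two points of $\bd F$, so $\alpha$ is elliptic. The representatives that fix an edge form a single class. If $\alpha$ fixes a vertex $v$ and no edge, then all its fixed points lie in $\bd F_v$. In that case $F_v$ is nonabelian, and $\alpha$ is determined by the singular automorphism $\alpha|F_v$. The bound follows by induction on rank.

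For (3), let $\alpha$ be a singular representative of $(\phi\psi)^k$ that fixes $P\notin\bd\Fix(\alpha)$. By (1) and (2), after passing to a power of $\alpha$ there is a representative $\beta$ of $\psi^k$ that fixes $P$. The commutator of $\alpha$ and $\beta$ is inner and fixes $P$, so it is trivial. If $\Fix(\alpha)$ is trivial, then $\beta$ permutes the finitely many fixed points of $\alpha$ in $\bd F$. Otherwise $\beta$ has two periodic points in $\bd\Fix(\alpha)$, by (F4). So, after passing to powers again, $\alpha$ and $\beta$ have three common fixed points. Then $\alpha\beta^{-1}$ and $\beta$ are singular representatives of $\phi^k$ and $\psi^k$ that fix $P$. The intersection $\bd\Fix(\alpha\beta^{-1})\cap\bd\Fix(\beta)$ lies in $\bd\Fix(\alpha)$ and so does not contain $P$. Hence $F\cdot P\in\Ray(\phi)\cup\Ray(\psi)$.
\end{proof}

\begin{definition}
A subgroup $H<\IA(F,3)$ is \emph{tame} if it is PG and every ray of every element of $H$ has finite $H$-orbit.
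\end{definition}

\begin{lemma}\label{tame}
Subgroups of tame groups are tame, and so is the product of two commuting tame groups. If a tame group preserves the conjugacy class of a nonabelian free factor $U$, then its image in $\Out(U)$ is tame.
\end{lemma}

\begin{proof}
The statement about subgroups is clear. Let $H_1$ and $H_2$ be tame and commute, and let $h_i\in H_i$. By Lemma~\ref{invariants}, $h_1h_2$ is PG, and any of its rays is a ray of one factor, say $h_1$. This ray has finite orbit under $H_1$ by tameness, and under $H_2$ because $H_2$ permutes $\Ray(h_1)$.

For the last statement, a singular representative of $\phi^k|U$ extends to a singular representative $\alpha$ of $\phi^k$, and $\bd\Fix(\alpha|U)=\bd\Fix(\alpha)\cap\bd U$. Since $U$ is malnormal, distinct $U$-orbits in $\bd U$ lie in distinct $F$-orbits. So $\Ray(\phi|U)$ injects equivariantly into $\Ray(\phi)$.
\end{proof}

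\subsection{Images of twists are tame}

\begin{proposition}\label{FP}
For every decomposition $(C,D)$ and every $y\in\B$, there is a deep subgroup $H<C$ such that $\Phi E_y(H)$ is defined and tame.
\end{proposition}

\begin{proof}
Choose $z\in\B\setminus\{y,\bar y\}$. The three homomorphisms $E_y$, $E_z$ and $w\mapsto E_y(w)E_z(w)$ are conjugate in $\Out(F_n)$. Indeed, the third becomes $E_y$ in the basis in which $z$ is replaced by $\bar yz$.

Let $\Gamma_0<\Gamma$ be a finite index normal subgroup of $\Out(F_n)$ with $\Phi(\Gamma_0)\subset\IA(F,3)$, and put $K=E_y^{-1}(\Gamma_0)$. For a homomorphism $E:K\to\Gamma_0$ and $\gamma\in\Out(F_n)$, put $E^\gamma=\Phi\circ i_\gamma\circ E$. Up to conjugacy in $\Out(F)$, this depends only on the coset $\Gamma_0\gamma$.

\medskip\noindent\emph{Claim. Let $w\in H<K$. Let $I=\Lam$, or let $I=\Ray$ and assume that all the groups $E_y^\gamma(H)$ are PG. Then for each $\gamma$, every element of $I(E_y^\gamma(w))$ has finite orbit under $E_y^\gamma(H)$.}

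\medskip
Let $I_\infty(E^\gamma)$ be the set of elements of $I(E^\gamma(w))$ with infinite $E^\gamma(H)$-orbit. The number
$$N(E)=\sum_{\Gamma_0\gamma}|I_\infty(E^\gamma)|$$
is finite and does not change when $E$ is conjugated in $\Out(F_n)$.

Let $\lambda\in I_\infty(E_y^\gamma)$. It is not in $I(E_z^\gamma(w))$, because that set is finite and invariant under $E_y^\gamma(H)$. By Lemma~\ref{invariants}, it therefore lies in $I((E_yE_z)^\gamma(w))$. Moreover $E_z^\gamma(H)$ permutes $I(E_y^\gamma(w))$, so $E_z^\gamma(H')$ fixes $\lambda$ for some finite index subgroup $H'<H$. Thus $\lambda\in I_\infty((E_yE_z)^\gamma)$. By symmetry, $I_\infty(E_y^\gamma)$ and $I_\infty(E_z^\gamma)$ are disjoint subsets of $I_\infty((E_yE_z)^\gamma)$. Hence
$$N(E_y)=N(E_yE_z)\ge N(E_y)+N(E_z)=2N(E_y).$$
So $N(E_y)=0$, which proves the claim.

Apply the claim with $H=K$ and $I=\Lam$. Fix $\gamma$, and let $O_\gamma=\bigcup_{w\in K}\Lam(E_y^\gamma(w))$. Any finitely many $\lambda_1,\dots,\lambda_k\in O_\gamma$ are fixed by a finite index subgroup of $E_y^\gamma(K)$, and each $\PF_{\lambda_i}$ is nonzero on this subgroup. Some element of the subgroup lies in none of the kernels, so (F1) bounds $k$. Thus $O_\gamma$ is finite.

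Choose $K'<K$ of finite index so that $E_y^\gamma(K')$ fixes $O_\gamma$ pointwise for every $\gamma$, and let $H=[K',K']$. By (F1), every $E_y^\gamma(H)$ is PG. The claim with $I=\Ray$ now shows that $\Phi E_y(H)$ is tame.
\end{proof}

\section{Twist trees}\label{s:trees}

We next show that a tame group acts by twists on a free splitting, once it is replaced by a term of its derived series. The normal form we use resembles the efficient Dehn twists of Cohen and Lustig \cite{CL} and the canonical splittings of \cite{GH2}.

\subsection{Definition and first properties}

Let $\rho:H\to\Out(F)$ be a homomorphism whose image preserves a free splitting $T$. Suppose that we are given an $F$-invariant orientation of the edges, and a lift $s_v$ of $\rho$ for each vertex $v$, such that:
\begin{enumerate}
\item[(T1)] $s_v(H)$ fixes $v$ and every edge that ends at $v$, and $s_{xv}(h)=xs_v(h)x^{-1}$ for all $x\in F$.
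\end{enumerate}
In particular $s_v(H)$ fixes $F_v$ pointwise. If the edge $e$ runs from $v$ to $u$, then $s_e:=s_u$ is the unique lift that fixes $e$. We have
$$s_e(h)=\tau_e(h)s_v(h)$$
for a homomorphism $\tau_e:H\to F_v$, the \emph{twistor} of $e$. Note that $\tau_{xe}=i_x\circ\tau_e$ and $s_v(h)e=\tau_e(h)^{-1}e$.

\begin{definition}
These data form a \emph{twist tree} for $\rho$ if in addition:
\begin{enumerate}
\item[(T2)] every twistor has nonabelian image;
\item[(T3)] distinct edges have distinct twistors.
\end{enumerate}
\end{definition}

A nontrivial twistor determines the initial vertex of its edge, so (T3) only concerns edges with the same initial vertex. By (T2), initial vertices have nonabelian stabilizers. It follows that distinct edges have distinct branches. By Lemma~\ref{germ}, a twist tree for $\rho$ is also one for the restriction of $\rho$ to any normal subgroup with virtually solvable quotient, and hence to any subgroup containing such a normal subgroup.

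\begin{lemma}\label{fold}
Suppose that (T1) holds for a cocompact $F$-tree with trivial edge stabilizers, and that each twistor is trivial or has nonabelian image. Collapse the edges with trivial twistor, and then fold together edges with equal twistors. The minimal subtree of the result is a twist tree.
\end{lemma}

\begin{proof}
Both operations are $F$-equivariant. If $e$ and $e'$ begin at $v$ and have the same twistor $\tau$, then $s_v(h)$ moves both as $\tau(h)^{-1}$ does. So the operations are equivariant under the whole preimage of $\rho(H)$ in $\Aut(F)$. They only identify vertices that carry the same lift, so (T1) persists. An element of $F$ that fixes an edge of the new tree centralizes the image of its twistor, and so is trivial. Conditions (T2) and (T3) hold by construction.
\end{proof}

A pair of distinct edges $e,e'$ at a vertex $v$ of a twist tree is a \emph{twisted turn} if they do not both end at $v$. In that case $s_e=\tau s_v$ and $s_{e'}=\tau's_v$ for distinct homomorphisms $\tau,\tau':H\to F_v$, each a twistor or trivial. Every embedded path of three edges contains a twisted turn.

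\begin{lemma}\label{noend}
No lift of $\rho$ fixes an end of a twist tree for $\rho$.
\end{lemma}

\begin{proof}
Suppose that $s(H)$ fixes an end. After replacing $H$ by $[H,H]$, each element of $s(H)$ fixes a half-line converging to this end.

There is a finite list of homomorphisms $\tau_i:H\to F$ such that the pair $\{\tau,\tau'\}$ of any twisted turn is conjugate to some $\{\tau_i,i_x\circ\tau_j\}$ with $\tau_i(H)$ nonabelian. Choose a finite set $L\subset H$ whose image under each such $\tau_i$ contains two noncommuting elements. For each $i$ and $j$, at most one $x$ satisfies $\tau_i=i_x\circ\tau_j$ on $L$. So after adding finitely many elements to $L$, we have $s_e|L\ne s_{e'}|L$ at every twisted turn. But $s(L)$ fixes a half-line, and $s_e|L=s|L$ for each edge $e$ of it. This is a contradiction.
\end{proof}

\subsection{Existence}

\begin{proposition}\label{exist}
If $H<\Out(F)$ is tame, then the inclusion of some term of the derived series of $H$ has a twist tree.
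\end{proposition}

\begin{proof}
We use induction on the rank of $F$, and replace $H$ by terms of its derived series as needed. By Lemma~\ref{kolchin}, $H$ preserves a one-edge free splitting $T_0$. Let $v$ be a vertex with nonabelian stabilizer $U$. By Lemma~\ref{tame} and induction, we may assume that $H\to\Out(U)$ has a twist tree $T_U$. Let $e$ be an edge of $T_0$ at $v$, and let $s$ be the lift of $H$ that fixes $e$. Then $s(H)$ preserves $U$ and so acts on $T_U$.

\medskip\noindent{\bf Step 1 (Axes are periodic): }Suppose that $s(h)$ is hyperbolic on $T_U$. We claim that some representative of a positive power of $h|U$ fixes the axis pointwise.

Let $P\in\bd U$ be an end of the axis, and suppose that $P\notin\bd\Fix(s(h))$. The other endpoint of $e$ has a nontrivial stabilizer, which $s(h)$ preserves. By (F4) a power of $s(h)$ is singular, so $F\cdot P\in\Ray(h)$. By tameness, a finite index normal subgroup $H'<H$ fixes $F\cdot P$. Since $P$ has trivial stabilizer in $F$, the representatives that fix $P$ form a lift of $H'$. This lift preserves $U$, because distinct conjugates of $U$ have disjoint boundaries. That contradicts Lemma~\ref{noend}.

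So $P\in\bd(\Fix(s(h))\cap U)$, and some $x\ne1$ in $U$ commutes with $s(h)$. As edge stabilizers are trivial, $x$ translates along the axis. Hence $x^ps(h)^q$ fixes the axis for some $p$ and some $q\ge1$.

\medskip\noindent{\bf Step 2 ($s(H)$ fixes a vertex of $T_U$): }By Lemma~\ref{noend}, it suffices to show that no element is hyperbolic. Suppose that $s(g)$ is, with attracting and repelling ends $g^+$ and $g^-$. Choose a twisted turn in its axis, with homomorphisms $\tau\ne\tau'$. The subgroup $H_0=\{h:\tau(h)=\tau'(h)\}$ is proper and is closed under taking roots. By Step 1, it contains every $h$ for which $s(h)$ is hyperbolic with axis through this turn. In particular $g\in H_0$.

Let $h\in H$. If $s(h)g^+\ne g^-$, then for large $k$ the element $s(g^khg^k)$ is hyperbolic with axis through the turn, so $h\in H_0$. The same argument with $g^{-1}$ applies if $s(h)g^-\ne g^+$. In the remaining case $s(h^2)$ fixes $g^+$, so $h^2\in H_0$ and again $h\in H_0$. Thus $H_0=H$, a contradiction.

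\medskip\noindent{\bf Step 3 (Assembling the tree): }Refine $T_0$ equivariantly by replacing each such $v$ with $T_U$, attaching each edge at a vertex given by Step 2. The preimage of $H$ in $\Aut(F)$ acts on the new tree, trivially modulo $F$. Edge stabilizers in $F$ are trivial, and $H$ has trivial image in $\Out(F_u)$ for every vertex $u$. Let $s_e$ denote the lift that fixes the edge $e$.

If $F_u$ is nonabelian, let $s_u$ be the unique lift that fixes $F_u$ pointwise. Otherwise, the lifts $s_e$ of the edges at $u$ differ by homomorphisms to the abelian group $F_u$. They agree once $H$ is replaced by $[H,H]$, and we let $s_u$ be their common value. After this replacement, each homomorphism $s_es_u^{-1}:H\to F_u$ is trivial or has nonabelian image. Subdivide each edge $e$, give the midpoint the lift $s_e$, and orient both halves toward the midpoint. Now (T1) holds, and Lemma~\ref{fold} completes the proof.
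\end{proof}

\subsection{Branches and additivity}

We now describe branches without reference to a tree. Let $C$ be a finitely generated nonabelian free group. Let $\rho$ be a germ on $C$ with values in $\Out(F)$, and let $\tau$ be a nontrivial germ on $C$ with values in $F$. There is at most one germ $s$ of a lift of $\rho$ such that $s(H)$ fixes $\tau(H)$ pointwise for some deep $H$. If there is none, put $Y(\rho,\tau)=\emptyset$. Otherwise let $Y(\rho,\tau)$ be the set of $\xi\in\bd F$ such that, for all sufficiently small deep $H$, the closure of
$$\{\tau(h)s(h)\xi:h\in H\}$$
is disjoint from the limit set of $\tau(H)$. We call $\tau$ a \emph{twistor of $\rho$} if $Y(\rho,\tau)\ne\emptyset$. The definition is natural: for $\alpha\in\Aut(F)$ and an isomorphism $\nu:C'\to C$,
\begin{equation}\label{natural}
Y(i_{[\alpha]}\circ\rho\circ\nu,\ \alpha\circ\tau\circ\nu)=\alpha Y(\rho,\tau).
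\end{equation}

Let $H_i$ be deep subgroups of free groups $C_i$, and let $T$ be a twist tree for $\rho:H_1\times\dots\times H_k\to\Out(F)$. Two nontrivial commuting subgroups of $F$ lie in a common cyclic group. So the twistor of an edge is nonabelian on one factor $H_i$ and trivial on the others. We call $i$ the \emph{type} of the edge, and regard its twistor as a germ on $C_i$. An edge is determined by its type and this germ.

\begin{lemma}[Additivity]\label{additive}
Suppose that $C_i=C$ for all $i$ in a nonempty set $I$ of indices. Let $\rho_I$ be the germ on $C$ obtained by restricting $\rho$ to the diagonal of these factors. Then $Y(\rho_I,\tau)$ is the disjoint union of the branches of the edges with twistor $\tau$ and type in $I$. These edges all begin at the same vertex.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{fold} to $\rho_I$. It collapses the edges of other types, and folds the edges in the statement into one edge, whose branch is the union of theirs. So we may assume that $k=1$.

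Suppose that the lift $s(H)$ fixes $\tau(H)$ pointwise. By Lemma~\ref{noend}, $\tau(H)$ has no hyperbolic element, so it fixes a vertex $v$. Then $s=s_v$, since both fix the nonabelian group $\tau(H)$. Conversely, such a lift exists if $\tau$ is the twistor of an edge. It remains to treat the case $\tau(H)\subset F_v$ and $s=s_v$.

If $\tau=\tau_e$, then $\tau s=s_e$ preserves the compact set $Y_e$, which misses $\bd F_v$. So $Y_e\subset Y(\rho,\tau)$. We show that no other point $\xi$ lies in $Y(\rho,\tau)$. If $\xi\in\bd F_v$, then $\tau(h)s(h)\xi=\tau(h)\xi$, and these points accumulate on the limit set of $\tau(H)$.

Otherwise $\xi$ lies in the compact set $Y'$ cut off from $v$ by an edge $e'$ at $v$, where $s_{e'}=\tau's_v$ and $\tau'\ne\tau$. A group is not the union of two proper subgroups, so every small deep $H$ contains an $h$ with $a=\tau(h)\ne1$ and $b=\tau'(h)\ne a$. Then $\tau(h^j)s(h^j)\xi\in a^jb^{-j}Y'$. Whether or not $a$ and $b$ commute, the elements $a^jb^{-j}\in F_v$ converge to a point of $\bd\langle a\rangle$. Hence so does $\tau(h^j)s(h^j)\xi$.
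\end{proof}

\section{Mapping branches to the boundary of a cofactor}\label{s:proj}

Fix a decomposition $(C,D)$ and a set $\B$ as in \S\ref{s:reduction}. Define $J:C\times D\to\Out(F_n)$ by $J(c,d)=[i_c*i_d]$, and let $J_C$ and $J_D$ be its restrictions to the factors. Let $X$ be the Cayley tree of $D$. For $b\in D$ and $y\in\B$, let $Z(b,y)\subset\bd D$ be the set of ends reached from $b$ through the edge $[b,by]$.

The twists defined by the basis $b\B\bar b$ are $E_{b,y}=i_{J_D(b)}\circ E_y$. For $w\in C$ they satisfy
\begin{equation}\label{relations}
\prod_{y\in\B}E_{b,y}(w)=J_C(w),\qquad E_{by,\bar y}(w)=\prod_{z\in\B\setminus\{y\}}E_{b,z}(w).
\end{equation}
It is enough to check this for $b=1$. The first product fixes $C$ and conjugates $D$ by $\bar w$, so it differs from $i_w*\mathrm{Id}$ by an inner automorphism. Both sides of the second relation send $y$ to $yw$, and send $z$ to $\bar wzw$ for $z\ne y^{\pm1}$.

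By Proposition~\ref{FP}, Lemma~\ref{tame} and \eqref{relations}, the image under $\Phi J_C$ of some deep subgroup of $C$ is tame. By symmetry the same holds for $\Phi J_D$. Lemma~\ref{tame} and Proposition~\ref{exist} therefore provide:
\begin{itemize}
\item a twist tree $T$ for $\Phi J$ on $H_C\times H_D$, where $H_C<C$ and $H_D<D$ are deep and normal;
\item for each $b\in D$, a twist tree $S_b$ for $(w_y)_{y\in\B}\mapsto\prod_y\Phi E_{b,y}(w_y)$, on a product of deep subgroups of $C$.
\end{itemize}

Let $\Sigma$ and $\Sigma^*$ be the sets of twistors of $\Phi J_C$ and of $\Phi J_D$. By Lemma~\ref{additive} we may identify them with the edges of $T$ of the two types, which we call \emph{$C$-edges} and \emph{$D$-edges}. The group $F$ acts on both sets by $x\sigma=i_x\circ\sigma$, freely and with finitely many orbits. Write $Y(\sigma)$ for the branch of $\sigma\in\Sigma\cup\Sigma^*$. For a nontrivial germ $\sigma$ on $C$, put $Y(\sigma;b,y)=Y(\Phi E_{b,y},\sigma)$. By Lemma~\ref{additive} and \eqref{relations}, this set is empty unless $\sigma\in\Sigma$, and for $\sigma\in\Sigma$
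\begin{equation}\label{partition}
Y(\sigma)=\bigsqcup_{y\in\B}Y(\sigma;b,y),\qquad Y(\sigma;by,\bar y)=Y(\sigma)\setminus Y(\sigma;b,y).
\end{equation}

Suppose that $\nu\in\Aut(D)$, that $[\mathrm{Id}*\nu]\in\Gamma$, and that $\alpha$ represents $\Phi([\mathrm{Id}*\nu])$. By \eqref{natural}, for $\sigma\in\Sigma$ and $\tau\in\Sigma^*$,
\begin{equation}\label{equiv}
\begin{gathered}
\alpha Y(\sigma)=Y(\alpha\circ\sigma),\qquad \alpha Y(\tau)=Y(\alpha\circ\tau\circ\nu^{-1}),\\
\alpha Y(\sigma;b,y)=Y(\alpha\circ\sigma;db,y)\quad\text{if }\nu=i_d .
\end{gathered}
\end{equation}
In particular $\alpha$ permutes $\Sigma$. Let $N_\sigma$ be the group of those $\nu$ for which $\alpha$ can be chosen with $\alpha\circ\sigma=\sigma$. It has finite index in $\Aut(D)$, because $F\backslash\Sigma$ is finite. For $\nu\in N_\sigma$ this choice of $\alpha$ is unique. We denote it by $\tilde\nu$, and $\nu\mapsto\tilde\nu$ is a homomorphism.

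\begin{lemma}\label{pi}
For each $\sigma\in\Sigma$ there is a continuous surjection $\pi_\sigma:Y(\sigma)\to\bd D$ such that $\pi_\sigma^{-1}(Z(b,y))=Y(\sigma;b,y)$. If $i_d\in N_\sigma$, then $\pi_\sigma(\tilde i_d\xi)=d\,\pi_\sigma(\xi)$.
\end{lemma}

\begin{proof}
Given $\xi\in Y(\sigma)$, direct the edge $[b,by]$ of $X$ away from $b$ if $\xi\in Y(\sigma;b,y)$. By \eqref{partition}, each edge receives exactly one direction, and exactly one edge leaves each vertex. So all edges point toward a single end, which we call $\pi_\sigma(\xi)$. The formula for preimages follows, and it implies continuity. Equivariance follows from \eqref{equiv}. The image is nonempty, compact and invariant under a finite index subgroup of $D$, so it is all of $\bd D$.
\end{proof}

\begin{corollary}\label{same}
The set of twistors of each $\Phi E_{b,y}$ is $\Sigma$. If $\sigma\in\Sigma$ and $c\in C$, then $\sigma\circ i_c\in\Sigma$. Adjacent decompositions $(C,D)$ and $(C,D')$ define the same set $\Sigma$.
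\end{corollary}

\begin{proof}
The first statement holds because $\pi_\sigma$ is onto. Let $D'$ be obtained by replacing $y$ with $cy$. The twists for the new basis are
\begin{equation}\label{newbasis}
E'_{cy}=E_y\circ i_c^{-1},\qquad E'_{(cy)^{-1}}=E_{\bar y},\qquad E'_z=E_z\quad(z\ne y^{\pm1}).
\end{equation}
Comparing $E'_z$ with $E_z$ shows that $(C,D')$ defines the same set $\Sigma$. Comparing $E'_{cy}$ with $E_y$, and using \eqref{natural}, then shows that $\Sigma\circ i_c=\Sigma$.
\end{proof}

Thus $S_b$ has exactly one edge $(\sigma,y)$ for each $\sigma\in\Sigma$ and $y\in\B$. Its branch is $Y(\sigma;b,y)$, and its initial vertex $o_b(\sigma)$ does not depend on $y$. All the results of this section also hold with $C$ and $D$ exchanged.

\section{Constructing the covering}\label{s:cover}

We keep the notation of \S\ref{s:proj} and assume that $\Sigma\ne\emptyset$. Our goal is to recognize $T$ as a subdivision of the Bass--Serre tree of $C*D$.

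\subsection{An action of $F_n$ on twistors}

\begin{lemma}\label{pairing}
If an edge of $T$ ends at $u$, then $u$ has valence two, and it is the terminal vertex of one $C$-edge and one $D$-edge.
\end{lemma}

\begin{proof}
By symmetry, assume that a $C$-edge $\sigma$ runs from $v$ to $u$. For $h\in H_D$ we have $s_u(h)=s_v(h)$. This automorphism fixes the image of $\sigma$, so it equals $\tilde i_h$. Since $H_D$ has no fixed point in $\bd D$, Lemma~\ref{pi} shows that $s_u(H_D)$ has no fixed point in $Y(\sigma)$.

Now $s_u(H_D)$ fixes $\bd F_u\subset Y(\sigma)$. So $F_u$ is trivial, and no edge begins at $u$. If a second $C$-edge ran from $v'$ to $u$, then $s_u(H_D)=s_{v'}(H_D)$ would fix $\bd F_{v'}\subset Y(\sigma)$. So $\sigma$ is the only $C$-edge at $u$. As $T$ is minimal, there is a $D$-edge at $u$, and by symmetry there is only one.
\end{proof}

We obtain an $F$-equivariant bijection $\sigma\mapsto\sigma^*$ from $\Sigma$ to $\Sigma^*$, characterized by $Y(\sigma^*)=\bd F\setminus Y(\sigma)$. By Corollary~\ref{same}, the formulas
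$$\sigma\cdot c=\sigma\circ i_c\quad(c\in C),\qquad(\sigma\cdot d)^*=\sigma^*\circ i_d\quad(d\in D)$$
define a right action of $F_n=C*D$ on $\Sigma$. It commutes with the left action of $F$.

\begin{proposition}\label{transitive}
The action of $F_n$ on $\Sigma$ is simply transitive.
\end{proposition}

The proof occupies the rest of this section. Fix $\sigma\in\Sigma$ and put $\tau=\sigma^*$. Let $v$ be the initial vertex of the edge $\tau$, and put $U=F_v$. The twistors $\tau\circ i_d$ have the same image on $H_D$, so their edges all begin at $v$. Hence
\begin{equation}\label{inside}
\bd U\subset Y(\sigma\cdot d)\quad\text{for all }d\in D.
\end{equation}
Let $D_1<D$ be the stabilizer of the orbit $F\sigma$; it has finite index. The equation $\sigma\cdot d=\tau(d)\sigma$ holds for $d\in H_D$. We use it to extend $\tau$ to a homomorphism $\tau:D_1\to U$. Put $\Lambda=\bd(\tau(D_1))\subset\bd U$.

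\begin{lemma}\label{injective}
The homomorphism $\tau:D_1\to U$ is injective, and so induces a homeomorphism $\bd\tau:\bd D\to\Lambda$. For all $a,b\in D$ and $y\in\B$,
$$Y(\sigma\cdot a\bar b;\,b,y)\cap\Lambda=\bd\tau(Z(a,y)).$$
\end{lemma}

\begin{proof}
For $h\in H_D$ we have $\tilde i_h=\tau(h)s_v(h)$, by the proof of Lemma~\ref{pairing}. So $\pi_\sigma(\tau(h)\xi)=h\pi_\sigma(\xi)$ for $\xi\in\bd U$. The normal subgroup $H_D$ acts minimally and faithfully on $\bd D$. Hence $\pi_\sigma(\bd U)=\bd D$, and $\tau$ is injective on $H_D$. The kernel of $\tau$ on $D_1$ then commutes with $H_D$, so it is trivial.

The map $f=\pi_\sigma\circ\bd\tau$ from $\bd D$ to itself is continuous and $H_D$-equivariant, hence onto. Let $h\ne1$ in $H_D$ have attracting and repelling points $h^\pm$. Choose $\eta\ne h^-$ with $f(\eta)\ne h^-$. Then $f(h^+)=\lim h^kf(\eta)=h^+$. The points $h^+$ are dense, so $f$ is the identity.

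Applied to $\sigma\cdot d$ in place of $\sigma$, this gives $\pi_{\sigma\cdot d}(\bd\tau(d\eta))=\eta$. Therefore $Y(\sigma\cdot d;b,y)\cap\Lambda=\bd\tau(Z(db,y))$. Take $d=a\bar b$.
\end{proof}

\begin{lemma}\label{hull}
The group $\tau(D_1)$ acts freely on $S_b$. Let $X_b$ be its minimal subtree. There is a $\tau$-equivariant homeomorphism $X\to X_b$ that takes each vertex $a$ to $o_b(\sigma\cdot a\bar b)$, and an initial segment of $[a,ay]$ to the edge $(\sigma\cdot a\bar b,y)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{injective}, the edges $(\sigma\cdot a\bar b,y)$, $y\in\B$, partition $\Lambda$ just as the edges of $X$ at $a$ partition $\bd D$. So any two points of $\Lambda$ are separated by an edge of $S_b$. Thus no nontrivial element of $\tau(D_1)$ is elliptic, and $X_b$ is a locally finite tree with set of ends $\Lambda$.

Three ends of $X$ with median $a$ correspond to three ends of $X_b$ with median $o_b(\sigma\cdot a\bar b)$. So these vertices are exactly the branch points of $X_b$. In either tree, two branch points are neighbors if and only if their partitions contain complementary sets. The lemma follows.
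\end{proof}

\subsection{The averaging argument}

So far $U$ could be much larger than $\tau(D_1)$. The difficulty in excluding this is that $H_D$ may have infinite index in $D$, and the rest of $D$ may act on $U$ by automorphisms that are not inner. The next proof is in essence a Lefschetz number computation, carried out with rotation vectors of invariant measures.

\begin{proposition}\label{average}
$\bd U=\Lambda$. Equivalently, $\tau(D_1)$ has finite index in $U$.
\end{proposition}

\begin{proof}
Suppose that $\Omega=\bd U\setminus\Lambda$ is not empty.

\medskip\noindent{\bf Step 1 (An abelian group acting on $\Omega$): }Let $G<D_1$ be a characteristic finite index subgroup of $D$ with $i_g\in N_\sigma$ for all $g\in G$. Let $\nu\in N_\sigma$. Since $\tilde\nu$ preserves $Y(\sigma)$, it preserves $Y(\tau)$. So \eqref{equiv} and Lemma~\ref{germ} give
\begin{equation}\label{intertwine}
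\tilde\nu\circ\tau=\tau\circ\nu\quad\text{on }G.
\end{equation}
Thus $\tilde\nu$ preserves $\Lambda$. It also permutes the branches of $T$. By Lemma~\ref{pairing} every edge at $v$ begins at $v$, so $\bd U$ is the complement of the union of the branches that miss $\Lambda$. Hence $\tilde\nu$ preserves $\bd U$ and $U$.

For $g\in G$ put $q(g)=\tau(g)^{-1}\tilde i_g\in\Aut(F)$. By \eqref{intertwine}, $q$ is a homomorphism, $q(g)$ fixes $\tau(G)$ pointwise, and $\tilde\nu q(g)\tilde\nu^{-1}=q(\nu(g))$. Let $Q$ be the image of $q(G)$ in $\Aut(U)$. On $G\cap H_D$ we have $q=s_v$, which is trivial on $U$. So $Q$ is virtually solvable. By (F2), after shrinking $G$ we may assume that $Q$ is free abelian. Both $Q$ and the automorphisms $\tilde\nu$ act on the compact space $\Omega/\tau(G)$. This space carries a $Q$-invariant probability measure, since $Q$ is abelian.

\medskip\noindent{\bf Step 2 (Positions in $X$): }Put $W_b(a,y)=Y(\sigma\cdot a\bar b;b,y)\cap\Omega$. A point $\xi\in\Omega$ determines a vertex or an end of $S_b$, which is not an end of $X_b$. Consider its nearest point in $X_b$. By \eqref{inside} and \eqref{partition}, at each branch point of $X_b$ the point $\xi$ lies beyond one of the edges of $X_b$. So the nearest point is not a branch point. By Lemma~\ref{hull}, it lies in the interior of a unique edge $j_b(\xi)$ of $X$. We have $\xi\in W_b(a,y)$ if and only if $j_b(\xi)$ is $[a,ay]$ or lies beyond that edge as seen from $a$. The map $j_b$ is locally constant, and $j_b(\tau(g)\xi)=g\,j_b(\xi)$.

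By \eqref{equiv} and \eqref{intertwine}, $\tilde i_g$ takes $\sigma\cdot d$ to $\sigma\cdot gd\bar g$. So $q(g)$ takes $\sigma\cdot d$ to $\sigma\cdot d\bar g$, and hence $q(g)W_b(a,y)=W_{gb}(a,y)$. That is,
\begin{equation}\label{shift}
j_{gb}=j_b\circ q(g)^{-1}\quad(g\in G).
\end{equation}

Identify $H_1(D;\R)$ with $\R^r$ using the basis $y_1,\dots,y_r$. Map $X$ to $\R^r$ by sending each vertex $a$ to its homology class $\underline a$, and extending linearly over edges. Let $\ell_b(\xi)=(\ell_b^1(\xi),\dots,\ell_b^r(\xi))$ be the image of the midpoint of $j_b(\xi)$. Let $\epsilon_b^i(\xi)$ be $1$ if $j_b(\xi)$ is labelled $y_i$, and $0$ otherwise. Then $\sum_i\epsilon_b^i=1$. We claim that
\begin{equation}\label{drift}
\ell^i_{by_i}-\ell^i_b=\tfrac12\bigl(\epsilon_b^i+\epsilon^i_{by_i}\bigr).
\end{equation}
Let $p$ be the terminal vertex of $j_b(\xi)$ and $p'$ the initial vertex of $j_{by_i}(\xi)$, where edges are oriented by their labels. By \eqref{partition} and \eqref{inside},
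$$W_{by_i}(ay_i,\bar y_i)=\Omega\setminus W_b(a,y_i)\quad\text{for all }a\in D.$$
This says that $p$ and $p'$ lie on the same side of every edge $[a,ay_i]$. So their images in $\R^r$ have the same $i$th coordinate, which is \eqref{drift}.

\medskip\noindent{\bf Step 3 (Rotation vectors vanish): }Call a continuous map $\ell:\Omega\to\R^r$ a \emph{coordinate} if $\ell(\tau(g)\xi)=\underline g+\ell(\xi)$ for all $g\in G$. Each $\ell_b$ is a coordinate, and the difference of two coordinates descends to $\Omega/\tau(G)$. For $g\in G$ and a $Q$-invariant probability measure $\mu$ on $\Omega/\tau(G)$, put
$$R_\mu(g)=\int\bigl(\ell\circ q(g)^{-1}-\ell\bigr)\,d\mu .$$
This does not depend on the coordinate $\ell$. For fixed $g$ it is bounded as $\mu$ varies.

Since $r\ge2$, some element of $\GL(r,\Z)$ has no eigenvalue of modulus one. By (F2), we can therefore choose $\nu\in N_\sigma$ so that $\tilde\nu|U$ centralizes $Q$ and the induced map $\nu_*$ on $\R^r$ has no such eigenvalue. If $\ell$ is a coordinate, then so is $\nu_*^{-1}\circ\ell\circ\tilde\nu$. It follows that $R_{\tilde\nu_*\mu}(g)=\nu_*R_\mu(g)$. So the vectors $\nu_*^kR_\mu(g)$, $k\in\Z$, are bounded, and $R_\mu(g)=0$.

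\medskip\noindent{\bf Step 4 (The contradiction): }Fix $\mu$, and put
$$M^i(b)=\int(\ell^i_b-\ell^i_1)\,d\mu,\qquad e^i(b)=\int\epsilon^i_b\,d\mu.$$
By \eqref{shift} and Step 3, both depend only on the coset $Gb$. Integrate \eqref{drift}, and sum over $i$ and over the cosets. Right multiplication by $y_i$ permutes the cosets, so
$$0=\sum_{Gb}\sum_i\bigl(M^i(by_i)-M^i(b)\bigr)=\sum_{Gb}\sum_ie^i(b)=[D:G].$$
This is absurd.
\end{proof}

\subsection{Proof of Proposition~\ref{transitive}}

We first show that the edges of $T$ at $v$ are exactly the edges $(\sigma\cdot d)^*$, $d\in D$. These are distinct, because $\tau$ is injective on $D_1$.

By Proposition~\ref{average} and Lemma~\ref{hull}, $U$ acts freely on $S_1$, with minimal subtree $X_1$. The image of a twistor $\sigma'\in\Sigma$ fixes $o_1(\sigma')$, so no $C$-edge begins at $v$. Suppose that the $D$-edge $\sigma'^*$ begins at $v$. The same two results, applied to $\sigma'$, show that the edges $(\sigma',y)$ lie in $X_1$ and begin at a branch point of it. By Lemma~\ref{hull} for $\sigma$, every such edge has the form $(\sigma\cdot d,z)$. Hence $\sigma'\in\sigma\cdot D$.

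Now erase the valence two vertices of $T$, merging each $\sigma$ with $\sigma^*$. By what we have just shown, and by symmetry, the result is a bipartite tree with edge set $\Sigma$. At vertices of one kind, the \emph{$D$-vertices}, the incident edges form a free orbit of $D$. At vertices of the other kind they form a free orbit of $C$. The tree is connected, so $C*D$ acts transitively on $\Sigma$. A nontrivial reduced word of $C*D$ traces a path without backtracking, so the action is free. \qed

\medskip
Choose $\sigma\in\Sigma$, and define $\kappa:F\to F_n$ by
$$x\sigma=\sigma\cdot\kappa(x).$$
This is a homomorphism, since the two actions commute. It is injective with image of finite index, since $F$ acts freely on $\Sigma$ with finitely many orbits. Changing $\sigma$ changes $\kappa$ by an inner automorphism of $F_n$. We let $\kappa(C,D)$ be the class of this covering. The bijection $\sigma\mapsto\sigma^*$ shows that $\kappa(D,C)$ is also defined and equals $\kappa(C,D)$.

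\section{Changing the decomposition}\label{s:move}

It remains to compare the coverings attached to different decompositions. We first describe the action of $D$ on $\Sigma$ using only the twists $E_y$.

\begin{lemma}\label{opposite}
For $\sigma\in\Sigma$ and $y\in\B$, the twistor $\sigma\cdot y$ is the unique $\sigma'\in\Sigma$ with
$$Y(\Phi E_{\bar y},\sigma')=\bd F\setminus Y(\Phi E_y,\sigma).$$
\end{lemma}

\begin{proof}
Uniqueness holds because distinct edges of $S_1$ have distinct branches. For each $D$-vertex $v$ of $T$, let $X(v)\subset S_1$ be the minimal subtree of $F_v$. By Lemma~\ref{hull} and Proposition~\ref{average}, the edges of $X(v)$ that meet its branch points are exactly the edges $(\sigma',z)$ for which $\sigma'^*$ begins at $v$. In particular the trees $X(v)$ cover $S_1$.

Let $v'\ne v$ be another $D$-vertex, and let $\sigma'^*$ be the first edge of the path from $v$ to $v'$. Then $Y(\sigma')$ contains $\bd F_v$ and misses $\bd F_{v'}$. This set is a union of branches of edges of $S_1$ that begin at $o_1(\sigma')$. So $X(v)$ and $X(v')$ can meet only at $o_1(\sigma')$, which is a branch point of $X(v)$.

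It follows that every edge of $X(v)$ begins at a branch point of $X(v)$, and that the other vertices of $X(v)$ have valence two in $S_1$. Take $v$ to be the initial vertex of $\sigma^*$. By Lemma~\ref{hull}, the edges $(\sigma,y)$ and $(\sigma\cdot y,\bar y)$ then end at a common vertex of valence two. So their branches are complementary.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
By hypothesis and (F2), $\Phi E_y$ is nontrivial on every deep subgroup of $C$. So $S_1$ is not a point, and $\Sigma\ne\emptyset$.

Let $(C,D)$ be any decomposition with $\Sigma\ne\emptyset$, and let $(C,D')$ be obtained by replacing a basis element $y$ with $cy$. By Corollary~\ref{same}, the two decompositions have the same set $\Sigma$. They give the same actions of $F$ and of $C$ on it. By \eqref{newbasis} and Lemma~\ref{opposite}, they give the same action of each $z\ne y^{\pm1}$. Moreover
$$Y(\Phi E'_{cy},\sigma)=Y(\Phi E_y,\sigma\cdot c)\quad\text{and}\quad E'_{(cy)^{-1}}=E_{\bar y}.$$
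So by Lemma~\ref{opposite}, the action defined by $(C,D')$ has $cy$ taking $\sigma$ to $(\sigma\cdot c)\cdot y$. Thus the two actions of $F_n$ coincide, and $\kappa(C,D')=\kappa(C,D)$. Since $\kappa(C,D)=\kappa(D,C)$, the same holds for moves that change $C$. Hence the class is defined for all decompositions with the given ranks, and (2) holds.

For (1), let $\hat\gamma$ represent $\gamma\in\Gamma$ and let $\alpha$ represent $\Phi(\gamma)$. By \eqref{natural}, the rule $\sigma\mapsto\sigma'=\alpha\circ\sigma\circ\hat\gamma^{-1}$ carries the sets $\Sigma$ and $\Sigma^*$ of $(C,D)$ bijectively to those of $(\hat\gamma C,\hat\gamma D)$, and it moves branches by $\alpha$. So it respects the pairing $\sigma\mapsto\sigma^*$, and it takes $x\sigma\cdot g$ to $\alpha(x)\sigma'\cdot\hat\gamma(g)$ for $x\in F$ and $g\in F_n$. The coverings $\kappa$ and $\kappa'$ defined by $\sigma$ and $\sigma'$ therefore satisfy $\kappa'\circ\alpha=\hat\gamma\circ\kappa$. This is (1).
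\end{proof}

\end{document}
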